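\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
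\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Superrigidity of regular hypersurfaces]
{Birational superrigidity of regular hypersurfaces over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14G17, 14J45, 14J70}
\keywords{Birational superrigidity, imperfect field, regular hypersurface, Cartier operator}

\begin{document}

\begin{abstract}
We prove that every regular hypersurface of degree $N\geq4$ in $\PP^N$ over a field of positive characteristic is birationally superrigid. No assumption is made on its geometric singularities: over the algebraic closure it may be nonreduced, a cone, or rational. The result applies to the generic fiber of any family of such hypersurfaces with smooth total space. The proof needs neither resolution of singularities nor Kodaira-type vanishing.
\end{abstract}
\maketitle

\section{Introduction}

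Let $X\subset\PP^N_k$ be a hypersurface of degree $N\geq4$. If $k=\C$ and $X$ is smooth, then $X$ is \emph{birationally superrigid}: every birational map from $X$ to the total space of a Mori fiber space is an isomorphism. This is the theorem of Iskovskikh--Manin for $N=4$ \cite{IM71} and of de Fernex in general \cite{dF13}.

In positive characteristic, generic smoothness fails. The generic fiber of a morphism between smooth varieties is a regular variety over an imperfect field, and it can become very singular after a purely inseparable extension; see \cite{PW22}. Thus the Fano varieties that arise from fibrations are regular rather than smooth, and their birational geometry cannot be read off over the algebraic closure. Bernasconi--Fanelli--Schneider--Zimmermann developed this birational geometry for regular surfaces \cite{BFSZ24}. In higher dimensions, the basic case to decide is the following.

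\begin{question}\label{ques}
Let $k$ be an imperfect field, and let $X\subset\PP^N_k$ be a regular hypersurface of degree $N\geq4$. Is $X$ birationally superrigid? Is it at least irrational over $k$?
\end{question}

We answer Question \ref{ques} affirmatively in every dimension and every positive characteristic.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic $p>0$, and let $X\subset\PP^N_k$ be a regular hypersurface of degree $N\geq4$.
\begin{enumerate}[(1)]
\item $X$ is birationally superrigid. In particular, every birational self-map of $X$ over $k$ is a linear automorphism.
\item Let $Y\to S$ be a surjective morphism of normal projective $k$-varieties with $Y$ birational to $X$ and $0<\dim S<\dim Y$. Then the canonical class of the generic fiber is pseudoeffective. In particular, $X$ is not ruled over $k$.
\end{enumerate}
\end{theorem}

The statement includes smooth hypersurfaces, but it does not reduce to them by base change. Example \ref{ex} gives, for every $p$, regular hypersurfaces covered by Theorem \ref{thm:main} that become rational over a purely inseparable extension, and others that become multiple hyperplanes.

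By the Noether--Fano method, Theorem \ref{thm:main} follows from a bound for the singularities of movable linear systems. Write $a_X(E)$ for the discrepancy of a prime divisor $E$ over $X$.

\begin{theorem}\label{thm:canonical}
Let $k$ be a field of characteristic $p>0$, and let $X\subset\PP^N_k$ be a regular hypersurface of degree $d\leq N$, where $N\geq4$. Let $m>0$, and let $g_1,g_2\in H^0(X,\OO_X(m))$ define divisors without a common component. Then
\begin{equation}\label{eq:canonical}
\min\{\ord_Eg_1,\ord_Eg_2\}\leq m\,a_X(E)
\end{equation}
for every prime divisor $E$ over $X$.
\end{theorem}

We first reduce to a field $k$ that is finitely generated over $\overline{\F}_p$. The local rings of $X$ are then essentially smooth over $\overline{\F}_p$, so we may differentiate along the ground field as well as along $X$. Taylor's formula for these derivatives shows that a form of degree $m$ vanishes to order at most $m$ along every subvariety of positive dimension. Hence a divisor $E$ violating \eqref{eq:canonical} is centered at a closed point $x$. We attach weights to $E$ that control both intersection multiplicities at $x$ and the drop of $\ord_E$ under differentiation. Explicit Cartier operators then produce forms of controlled degree that vanish to high order along $E$ and cut out $x$. This contradicts B\'ezout's theorem. At a nonsmooth point the operators have larger degree, and the degree $[\kappa(x):k]$ compensates for the loss.

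Over $\C$, Pukhlikov treated smooth quintic fourfolds and general hypersurfaces \cite{Puk87,Puk98}, and de Fernex--Ein--Musta\c{t}\u{a} treated all smooth hypersurfaces with $N\leq12$ \cite{dFEM03}. The proofs for all $N$ in \cite{dF13} and, following Zhuang \cite{Zhuang20}, in the survey \cite{Kol19} rely on Nadel vanishing.

Several of our steps adapt known ideas. The residual curve in Proposition \ref{prop:mult} is Pukhlikov's construction for smooth hypersurfaces \cite{Puk02}. Proposition \ref{prop:weights}(3) refines the $4n^2$-inequality \cite{Puk98,Cor00}, and Proposition \ref{prop:weights}(4) refines the inequality of \cite{dFEM04}. The relation between discrepancies and codimensions of families of arcs comes from \cite{ELM04}, and from \cite{Zhu17} in positive characteristic. Our operators are modeled on the St\"ohr--Voloch formula for the Cartier operator of a plane curve \cite{SV87}. Differentiating sections to shrink a base locus is a technique familiar from \cite{EKL95}.

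Section \ref{sec:prelim} contains the reduction of the ground field and the local inequalities. Sections \ref{subsec:mult} and \ref{subsec:operators} prove the bound on orders of vanishing and construct the operators. Theorem \ref{thm:canonical} is proved in Section \ref{subsec:points}, and Theorem \ref{thm:main} in Section \ref{subsec:rigidity}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{subsec:notation}

All fields have characteristic $p>0$, and $\F\coloneqq\overline{\F}_p$. Varieties over $k$ are integral, but need not be geometrically integral. The canonical class of a normal variety is defined by its dualizing sheaf over $k$. If $K_X$ is $\Q$-Cartier and $E$ is a prime divisor on a normal birational model $h\colon W\to X$, then $a_X(E)$ is the coefficient of $E$ in $K_W-h^*K_X$. We call $X$ \emph{terminal} if $a_X(E)>0$ for all exceptional $E$. The order $\ord_Eg$ of a section of a line bundle is computed in a local trivialization. For a local ring $R$, we write $\mult R$ for its Hilbert--Samuel multiplicity.

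A \emph{Mori fiber space} is a morphism $\phi\colon Y\to S$ of normal projective $k$-varieties such that $\phi_*\OO_Y=\OO_S$, $\dim S<\dim Y$, $Y$ is $\Q$-factorial and terminal, $\rho(Y/S)=1$, and $-K_Y$ is $\phi$-ample. A Weil divisor $D$ on a normal projective variety is \emph{pseudoeffective} if, for an ample divisor $L$, the class $D+\epsilon L$ is $\Q$-linearly equivalent to an effective divisor for arbitrarily small rational $\epsilon>0$.

Let $X\subset\PP^N_k$ be a regular hypersurface of degree $d$ and dimension $n=N-1\geq3$, with hyperplane class $H$. Then $X$ is integral, $H^0(X,\OO_X)=k$, and $K_X\sim(d-N-1)H$. By the Grothendieck--Lefschetz theorem for complete intersections of dimension at least three \cite[Expos\'e XII, Corollaire 3.7]{SGA2}, we have $\Cl X=\Pic X=\Z H$.

We use B\'ezout's theorem in the following form \cite[\S12.3]{Ful98}. If a closed point $x\in X$ is an isolated common zero of forms $h_1,\ldots,h_n$, then
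\begin{equation}\label{eq:bezout}
[\kappa(x):k]\cdot\length\OO_{X,x}/(h_1,\ldots,h_n)\leq d\prod_{i=1}^n\deg h_i.
\end{equation}
The left side is the dimension of an Artinian $k$-algebra, so \eqref{eq:bezout} follows from the same statement over $\overline k$.

\subsection{The ground field and absolute derivatives}\label{subsec:field}

A counterexample to Theorem \ref{thm:canonical} involves only finitely many coefficients. We can therefore move it to a convenient field without losing regularity.

\begin{lemma}\label{lem:field}
It suffices to prove Theorem \ref{thm:canonical} when $k$ is finitely generated over $\F$.
\end{lemma}

\begin{proof}
Given $X,g_1,g_2,E$, choose a birational morphism $W\to X$ with $W$ regular and affine such that $E$ is a Cartier divisor on $W$. These data descend to a finitely generated subfield $k_0\subseteq k$. By faithful flatness, the descended schemes $X_0$ and $W_0$ are regular and integral, and the descended divisor $E_0$ is integral. Dualizing sheaves commute with field extensions, and $(E_0)_k=E$. Hence the discrepancy and the orders of $g_1,g_2$ are the same for $E_0$ and $E$.

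The compositum $k_1\coloneqq k_0\F$ is separable algebraic over $k_0$. Thus $(X_0)_{k_1}$ and $(W_0)_{k_1}$ are regular and $(E_0)_{k_1}$ is reduced. Any component of $(E_0)_{k_1}$ has the same discrepancy and the same orders as $E_0$; see also \cite[proof of Lemma 2.1]{Lee26}. Finally, the codimension of $V(g_1,g_2)$ does not change under field extensions.
\end{proof}

Let $R$ be the local ring of a point, not necessarily closed, on a smooth $\F$-variety of dimension $s$. Since $\F$ is perfect, all local rings of a regular variety over a finitely generated extension of $\F$ are of this form. \emph{Coordinates} on $R$ are elements $z_1,\ldots,z_s$ such that $R$ is essentially \'etale over $\F[z_1,\ldots,z_s]$. They determine Hasse derivatives $D^I=D_1^{(i_1)}\cdots D_s^{(i_s)}$. The $D^I$ with $|I|\leq j$ form an $R$-basis of the $\F$-linear differential operators of order at most $j$ \cite[16.11.2]{EGA}. If $\m$ is the maximal ideal and $\kappa$ is the residue field, then the sequence
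\begin{equation}\label{eq:conormal}
0\longrightarrow\m/\m^2\longrightarrow\Omega_{R/\F}\otimes\kappa\longrightarrow\Omega_{\kappa/\F}\longrightarrow0
\end{equation}
is exact. Spreading out over $\F$ also shows that the discrepancy of a divisor $E\subset W$ centered at $\m$ is $\ord_E\det(\partial z_i/\partial y_l)$, where $y_1,\ldots,y_s$ are coordinates on $\OO_{W,E}$.

\begin{lemma}\label{lem:taylor}
Let $R$ be as above, let $\p\subset R$ be a prime ideal, and let $g\in R\cap\p^\mu R_\p$. Let $\varphi,\psi\colon R\to V$ be homomorphisms of $\F$-algebras that agree modulo an ideal $\mathfrak d\subset V$. If $\varphi(\p)=0$, then $\psi(g)\in\mathfrak d^\mu$.
\end{lemma}

\begin{proof}
Taylor's formula gives
\[
\psi(g)\equiv\sum_{|I|<\mu}\varphi(D^Ig)\,(\psi(z)-\varphi(z))^I\pmod{\mathfrak d^\mu}.
\]
For $|I|<\mu$, we have $D^Ig\in R\cap\p R_\p=\p$.
\end{proof}

\subsection{Weights of a divisorial valuation}\label{subsec:weights}

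The next proposition says that an arbitrary divisorial valuation satisfies several inequalities that are evident for a weighted blow-up. It is essential that one set of weights works for all of them.

\begin{proposition}\label{prop:weights}
Let $(R,\m,\kappa)$ be the local ring of a point on a smooth $\F$-variety, and put $n\coloneqq\dim R$. Let $E$ be a prime divisor centered at $\m$ with discrepancy $a$, and put $v\coloneqq\ord_E$. Let $g_1,g_2\in\m$ be a regular sequence. Then there exist positive integers $r_1,\ldots,r_n$ with the following properties.
\begin{enumerate}[(1)]
\item $r_n=v(\m)\leq r_i$ for every $i$, and $r_1+\cdots+r_{n-1}\leq a$.
\item If $\Phi$ is an $\F$-linear differential operator on $R$ of order at most $j$, then $v(\Phi g)\geq v(g)-jr_1$ for every $g\in R$.
\item $v(g_1)v(g_2)\leq r_1r_2\cdot\mult R/(g_1,g_2)$.
\item For every system of parameters $h_1,\ldots,h_n$ of $R$,
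\[
v(h_1)\cdots v(h_n)\leq r_1\cdots r_n\cdot\length R/(h_1,\ldots,h_n).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s$ be the dimension of the variety.

\emph{Step 1: coordinates.}
Lift a separating transcendence basis of $\kappa/\F$ to $z_{n+1},\ldots,z_s\in R$. Choose a primitive element of $\kappa$ over the field that they generate, with minimal polynomial $Q$. As $Q$ is separable, this element has a lift $z_1$ with $Q(z_1)\notin\m^2$. Complete $Q(z_1)$ to a regular system of parameters by $z_2,\ldots,z_n$. Then $z_1,\ldots,z_s$ are coordinates, and the localization of $\F[z]$ at $\m\cap\F[z]$ has the same completion as $R$. Both properties are preserved by $\F$-linear changes of the $z_i$.

Consider the following conditions on a regular system of parameters $x_1,\ldots,x_n$ of $\widehat R$:
\begin{enumerate}[(a)]
\item $v(x_n)=v(\m)$;
\item the initial forms of $g_1$ and $g_2$ each contain a pure power of $x_1$;
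\item $x_3,\ldots,x_n$ generate a reduction of the maximal ideal of $\widehat R/(g_1,g_2)$.
\end{enumerate}
They hold whenever the induced basis of $\m/\m^2$ lies in a certain nonempty Zariski open set. By \eqref{eq:conormal}, the derivations $\partial/\partial z_i$ define a surjection $\kappa^s\to(\m/\m^2)^\vee$. Moreover, $\F^s$ is Zariski dense in $\kappa^s$. After a general $\F$-linear change of coordinates, any $n$ of these derivations, in any order, therefore give a basis of $(\m/\m^2)^\vee$ whose dual basis satisfies (a)--(c). We remain free to permute the $z_i$.

\emph{Step 2: the generic arc.}
Let $E$ lie on the normal model $W$. Choose coordinates $y_1,\ldots,y_s$ on $\OO_{W,E}$ such that $y_1$ is a uniformizer and the residues $\overline y_2,\ldots,\overline y_s$ form a separating transcendence basis of $\kappa(E)/\F$. Let $K\coloneqq\kappa(E)(y_{l,j}\mid 1\leq l\leq s,\ j\geq1)$, where the $y_{l,j}$ are indeterminates. The residue map lifts uniquely to an $\F$-homomorphism
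\[
\gamma\colon\OO_{W,E}\longrightarrow K[[t]],\qquad
y_l\longmapsto\overline y_l+\sum_{j\geq1}y_{l,j}t^j.
\]
We have $v=\ord_t\circ\gamma$, and $\gamma|_R$ extends continuously to $\widehat R$. Write $\gamma(z_i)=\sum_{j\geq0}z_{i,j}t^j$.

Let $K_i\subset\overline K$ be the algebraic closure of $\F(z_{l,j}\mid l>i,\ j\geq0)$. Let $r_i$ be the least $j$ such that $z_{i,j}\notin K_i$. We claim that all $r_i$ are finite and that
\begin{equation}\label{eq:sum}
r_1+\cdots+r_s\leq a+1.
\end{equation}
Let $\partial$ run through the $\F$-derivations of $K$, acting coefficientwise on $K[[t]]$. The vector $(\partial\gamma(y_l))_l$ takes every value in $tK[[t]]\oplus K[[t]]^{s-1}$. The determinant of $\gamma(\partial z_i/\partial y_l)$ has order $a$. By the chain rule, the vectors $(\partial\gamma(z_i))_i$ thus form a submodule of colength $a+1$ in $K[[t]]^s$. Truncating modulo $t^M$ and using that $\F$ is perfect, we obtain
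\[
\trdeg_\F\F(z_{i,j}\mid 1\leq i\leq s,\ j<M)\geq sM-a-1.
\]
On the other hand, fix integers $0\leq r_i'\leq r_i$. For large $M$, descending induction on $i$ shows that this field is algebraic over the subfield generated by the $z_{i,j}$ with $r_i'\leq j<M$. Its transcendence degree is then at most $sM-\sum r_i'$. This proves \eqref{eq:sum}.

The construction applies to every ordering of the coordinates, and $r_1$ depends only on which coordinate comes first. We fix an ordering for which $r_1$ is maximal.

By definition, $\gamma(z_i)=\alpha_i+t^{r_i}w_i$, where $\alpha_i\in K_i[t]$ and $w_i(0)$ is transcendental over $K_i$. Hence a polynomial $G=\sum_jG_j(Z-\alpha_i)^j$ with $G_j\in K_i((t))$ satisfies
\begin{equation}\label{eq:gauss}
\ord_tG(\gamma(z_i))=\min_j\{\ord_tG_j+jr_i\}.
\end{equation}
It follows that the $j$-th Hasse derivative in $Z$ lowers this order by at most $jr_i$. In particular, if $G$ has leading coefficient $G_{\mathrm{top}}$, then
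\begin{equation}\label{eq:leading}
\ord_tG(\gamma(z_i))\leq\ord_tG_{\mathrm{top}}+r_i\deg G.
\end{equation}

\emph{Step 3: proof of (1) and (2).}
Apply \eqref{eq:gauss} to an ordering in which $z_i$ comes first. By the maximality of $r_1$, we get $v(D_i^{(j)}g)\geq v(g)-jr_1$ for all $i,j$ and all $g\in\F[z]$. This inequality extends to the localization of $\F[z]$ by the Leibniz rule, and then to $R$ by $\m$-adic continuity. Since $\Phi$ is an $R$-linear combination of the $D^I$ with $|I|\leq j$, we obtain (2).

By Step 1 and \eqref{eq:conormal}, the residues of $z_{n+1},\ldots,z_s$ form a separating transcendence basis of $\kappa/\F$. Identify $\kappa$ with the coefficient field of $\widehat R$ containing $\F(z_{n+1},\ldots,z_s)$. Hensel's lemma gives $\gamma(\kappa)\subset K_n[[t]]$. For $i\leq n$, let $\xi_i\in\kappa$ be the residue of $z_i$, and put $x_i\coloneqq z_i-\xi_i$. The derivations $\partial/\partial z_1,\ldots,\partial/\partial z_n$ kill $\kappa$, so they are dual to $x_1,\ldots,x_n$. Thus $\widehat R=\kappa[[x_1,\ldots,x_n]]$, conditions (a)--(c) hold, and
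\[
\gamma\bigl(\kappa[[x_{i+1},\ldots,x_n]]\bigr)\subset K_i[[t]].
\]
After replacing $\alpha_i$ by $\alpha_i-\gamma(\xi_i)$, formulas \eqref{eq:gauss} and \eqref{eq:leading} hold with $x_i$ in place of $z_i$.

Since $\gamma(\xi_i)\in K_i[[t]]$, we have $r_i\geq v(x_i)\geq v(\m)\geq1$ for $i\leq n$. We now lower $r_n$ to $v(\m)$. Then (1) follows from \eqref{eq:sum}. By (a), the inequality \eqref{eq:leading} for $i=n$ remains true for polynomials in $x_n$ over $\kappa$, which is the only case needed below.

\emph{Step 4: proof of (3).}
By (b) and Weierstrass preparation, we may assume that $g_1,g_2$ are distinguished polynomials in $x_1$. Let $G\in\kappa[[x_2,\ldots,x_n]]$ be their resultant. Apply $\gamma$ to the coefficients of $g_1$ and $g_2$, and let $\beta_l$ and $\beta'_j$ be the respective roots in an algebraic closure of $K_1((t))$, listed with multiplicity. Put
\[
b_l\coloneqq\min\{r_1,\ord_t(\beta_l-\alpha_1)\},\qquad
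b_j'\coloneqq\min\{r_1,\ord_t(\beta_j'-\alpha_1)\}.
\]
These numbers lie in $[0,r_1]$. The right side of \eqref{eq:gauss} is a Gauss valuation, so $v(g_1)=\sum b_l$ and $v(g_2)=\sum b_j'$. Therefore,
\[
v(G)=\sum_{l,j}\ord_t(\beta_l-\beta_j')\geq\sum_{l,j}\min\{b_l,b_j'\}
\geq\sum_{l,j}\frac{b_lb_j'}{r_1}=\frac{v(g_1)v(g_2)}{r_1}.
\]
The order of $G(x_2,0,\ldots,0)$ is $\mu\coloneqq\length\widehat R/(g_1,g_2,x_3,\ldots,x_n)$. Since $R/(g_1,g_2)$ is Cohen--Macaulay, (c) gives $\mu=\mult R/(g_1,g_2)$. Up to a unit, $G$ is a monic polynomial of degree $\mu$ in $x_2$. Thus $v(G)\leq\mu r_2$ by \eqref{eq:leading}, and (3) follows.

\emph{Step 5: proof of (4).}
Let $0\neq g\in\kappa[x_1,\ldots,x_n]$ have lexicographically largest monomial $x_1^{i_1}\cdots x_n^{i_n}$. Applying \eqref{eq:leading} successively to $x_1,\ldots,x_n$ gives $v(g)\leq\sum_li_lr_l$. Hence the monomials with $\sum_li_lr_l<\lambda$ are linearly independent modulo $\mathfrak a_\lambda\coloneqq\{g\in\widehat R\mid v(g)\geq\lambda\}$, and
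\[
\length\widehat R/\mathfrak a_\lambda\geq\frac{\lambda^n}{n!\,r_1\cdots r_n}.
\]
Both sides of (4) are multiplied by $j$ when one $h_i$ is replaced by $h_i^j$. We may therefore assume that all $v(h_i)$ equal the same number $\lambda$. Then $(h_1,\ldots,h_n)^j\subset\mathfrak a_{j\lambda}$. Letting $j$ tend to infinity, we see that the multiplicity of the parameter ideal $(h_1,\ldots,h_n)$ is at least $\lambda^n/(r_1\cdots r_n)$. This multiplicity equals the colength, which proves (4).
\end{proof}

\section{Main results and proofs}\label{sec:results}

In Sections \ref{subsec:mult}--\ref{subsec:points}, the field $k$ is finitely generated over $\F$, and $X=V(f)\subset\PP^N_k$ is a regular hypersurface of degree $d\leq N$ and dimension $n=N-1\geq3$.

\subsection{Orders of vanishing along subvarieties}\label{subsec:mult}

The order of a form along a subvariety is measured in the regular local ring of $X$ at its generic point. We test it on curves in the possibly singular and nonreduced scheme $X_{\overline k}$. Lemma \ref{lem:taylor} makes this possible even when the curves pass through the nonsmooth locus.

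\begin{proposition}\label{prop:mult}
Let $0\neq g\in H^0(X,\OO_X(m))$, and let $S\subset X$ be a closed subvariety of positive dimension. Then $\ord_Sg\leq m$.
\end{proposition}

\begin{proof}
Put $\mu\coloneqq\ord_Sg$; we may assume that $\mu>0$. Let $C$ be the normalization of an integral curve in $S_{\overline k}$, and let $L$ be the pullback of $\OO(1)$ to $C$. The map $C\to\PP^N_{\overline k}$ is given by a vector $\sigma\in H^0(C,L)^{N+1}$. Choose $c_0\in C(\overline k)$, and choose $y_0\in X(\overline k)$ with $g(y_0)\neq0$. Let $\Lambda$ be the line joining $[\sigma(c_0)]$ and $y_0$.

Suppose that $\Lambda\subset X_{\overline k}$. Apply Lemma \ref{lem:taylor} to the map $\Lambda\to X$ and the constant map with value $[\sigma(c_0)]$. It shows that the nonzero form $g|_\Lambda$ vanishes to order at least $\mu$ at that point. Hence $\mu\leq m$.

Otherwise, choose $b\in\overline k^{\,N+1}$ with $[b]\in\Lambda$ and $f(b)\neq0$. Let $\lambda$ be the tautological section on the total space of $L$. The equation $f(\sigma+\lambda b)=0$ has the constant leading coefficient $f(b)$ in $\lambda$, so it defines a scheme finite and flat over $C$. This scheme has a point over $c_0$ at which $[\sigma+\lambda b]=y_0$, and $\lambda\neq0$ at this point. Let $T$ be the normalization of a reduced irreducible component through it. Then $T$ is a smooth projective curve, $\deg L_T>0$, and
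\[
0\neq\lambda\in H^0(T,L_T),\qquad 0\neq g(\sigma+\lambda b)\in H^0(T,L_T^{\otimes m}).
\]
The vector $\sigma+\lambda b$ vanishes nowhere, because $[b]\notin X_{\overline k}$. Thus $\sigma$ and $\sigma+\lambda b$ define two morphisms $T\to X$. They agree on the zero scheme of $\lambda$, and the first factors through $S$. By Lemma \ref{lem:taylor}, $\lambda^\mu$ divides $g(\sigma+\lambda b)$. Comparing degrees gives $\mu\leq m$.
\end{proof}

\subsection{Cartier operators and auxiliary forms}\label{subsec:operators}

Products of vector fields cannot detect the order of vanishing of a $p$-th power. We therefore construct global operators of order $q-1$, where $q$ is a power of $p$.

Fix a closed point $x\in X$ and a standard affine chart $\Spec P$ containing it, where $P=k[u_1,\ldots,u_N]$. We identify forms of degree $j$ with polynomials of degree at most $j$. Let $\tau_1,\ldots,\tau_b$ be a separating transcendence basis of $k/\F$. A vector $\alpha\in\F^{N+b}$ defines a derivation $h\mapsto h_\alpha$ of $P$ with constant coefficients in the coordinates $(u,\tau)$. We call $\alpha$ \emph{vertical} if its $\tau$-components vanish.

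For $\alpha,\beta\in\F^{N+b}$, the substitution $(u,\tau)\mapsto(u,\tau)+A\alpha+B\beta$ extends uniquely to an $\F$-algebra homomorphism
\[
\Theta\colon P\longrightarrow(P/f)[A,B]/(A^q,B^q)
\]
lifting the quotient map $P\to P/f$. Define
\[
\Phi_q(h)\coloneqq\text{the coefficient of $A^{q-1}B^{q-1}$ in }\Theta(f^{q-1}h),
\qquad
\partial h\coloneqq f_\beta h_\alpha-f_\alpha h_\beta.
\]
Note that $\partial$ induces a derivation of $P/f$.

\begin{lemma}\label{lem:cartier}
The map $\Phi_q$ has the following properties.
\begin{enumerate}[(1)]
\item It induces an $\F$-linear differential operator of order at most $q-1$ on $P/f$, and hence on every localization of $P/f$.
\item It raises degrees by at most $(q-1)N$. If $\alpha$ is vertical, then it raises degrees by at most $(q-1)(N-1)$.
\item Let $\p$ be a prime of $P/f$. For $c\in(P/f)_\p$ and $h_1,\ldots,h_{q-1}\in\p$,
\[
\Phi_q(ch_1\cdots h_{q-1})\equiv c\,\partial h_1\cdots\partial h_{q-1}\pmod\p.
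\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Theta(f)\in(A,B)$, so $\Theta(f)^q=0$ and $\Phi_q$ kills the ideal $(f)$. As $\Theta(f)^{q-1}\in(A,B)^{q-1}$, only the terms of $\Theta(h)$ of degree at most $q-1$ in $A,B$ contribute to $\Phi_q(h)$. This proves (1).

The substitution does not raise the degree in $u$. If $\alpha$ is vertical, then each factor $A$ replaces a factor $u_i$. This proves (2).

Modulo $\p$, every $\Theta(h_i)$ lies in $(A,B)$. Thus the left side of (3) is the coefficient of $A^{q-1}B^{q-1}$ in $(f_\alpha A+f_\beta B)^{q-1}G(A,B)$, where
\[
G(A,B)\coloneqq c\prod_i\bigl((h_i)_\alpha A+(h_i)_\beta B\bigr).
\]
Since $\binom{q-1}{i}\equiv(-1)^i\pmod p$, this coefficient is $G(f_\beta,-f_\alpha)$, as required.
\end{proof}

Put
\begin{equation}\label{eq:Nx}
N_x\coloneqq
\begin{cases}
N&\text{if $X$ is smooth over $k$ at $x$},\\
N+1&\text{otherwise}.
\end{cases}
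\end{equation}

\begin{proposition}\label{prop:forms}
Let $v=\ord_E$ be centered at $x$, and let $r_1>0$ satisfy Proposition \ref{prop:weights}(2) for $R=\OO_{X,x}$. Let $0\neq g\in H^0(X,\OO_X(m))$, and let $\theta$ be a real number with
\[
0<\theta<\frac{v(g)/m-r_1}{N_x}.
\]
Then, for some $j>0$, the point $x$ is isolated in the base locus of
\[
V_j\coloneqq\{h\in H^0(X,\OO_X(j))\mid v(h)\geq\theta j\}.
\]
\end{proposition}

\begin{proof}
The base locus of $V_{jj'}$ is contained in those of $V_j$ and $V_{j'}$. By Noetherianity, one of these base loci is contained in all the others, and it contains $x$ since $\theta>0$. It is therefore enough to find, for each closed subvariety $S\ni x$ of positive dimension, a member of some $V_j$ that does not vanish on $S$.

Let $\p\subset P/f$ be the ideal of $S$, and let $\mathfrak n$ be the maximal ideal of $(P/f)_\p$. Put $\mu\coloneqq\ord_Sg$. If $\mu=0$, then $g$ itself works. By Proposition \ref{prop:mult}, we may assume that $1\leq\mu\leq m$.

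Since $X$ is regular, \eqref{eq:conormal} shows that the absolute differential $df$ is a nonzero linear form on $\kappa(\p)^{N+b}$ and that its kernel surjects onto $(\mathfrak n/\mathfrak n^2)^\vee$. Choose $\alpha$ with $f_\alpha\notin\p$. If $X$ is smooth over $k$ at $x$, then it is smooth at the generic point of $S$, and we take $\alpha$ vertical. The linear map $\beta\mapsto f_\beta\alpha-f_\alpha\beta$ sends $\kappa(\p)^{N+b}$ onto $\ker df$. As $\F^{N+b}$ is Zariski dense, we can choose $\beta\in\F^{N+b}$ such that the initial form of $g$ in $\operatorname{Sym}^\mu(\mathfrak n/\mathfrak n^2)$ does not vanish on the functional induced by $\partial$. In particular, there is an element $w\in\p$ with $\partial w\notin\p$.

For a power $q$ of $p$, write $q-1=l\mu+c$ with $0\leq c<\mu$, and put $h_q\coloneqq\Phi_q(g^lw^c)$. The element $g^lw^c$ lies in $\mathfrak n^{q-1}$, and its initial form does not vanish on $\partial$. By Lemma \ref{lem:cartier}(3), $h_q\notin\p$. By Lemma \ref{lem:cartier}(1) and (2), we have $v(h_q)\geq lv(g)-(q-1)r_1$, and $h_q$ defines a form of degree
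\[
j_q\coloneqq lm+c\deg w+(q-1)(N_x-1).
\]
Since $\mu\leq m$, it follows that
\[
\liminf_{q\to\infty}\frac{v(h_q)}{j_q}
\geq\frac{v(g)-\mu r_1}{m+\mu(N_x-1)}
\geq\frac{v(g)-mr_1}{mN_x}>\theta.
\]
Thus $h_q\in V_{j_q}$ for large $q$.
\end{proof}

\subsection{Singularities of movable linear systems}\label{subsec:points}

A closed point need not be cut out by hyperplanes. The next lemma bounds multiplicities at all closed points, with an improvement at nonsmooth points of degree two.

\begin{lemma}\label{lem:degree}
Let $g_1,g_2\in H^0(X,\OO_X(m))$ define a subscheme $Z\subset X$ of codimension two, and let $x\in Z$ be a closed point. Then $\mult\OO_{Z,x}\leq Nm^2$. If $[\kappa(x):k]=2$ and $X$ is not smooth at $x$, then $\mult\OO_{Z,x}\leq Nm^2/2$.
\end{lemma}

\begin{proof}
The multiplicity is at most the colength of any parameter ideal. Since $Z$ is Cohen--Macaulay, a general linear projection $Z\to\PP^{n-2}_k$ is finite and flat of degree $dm^2$. The maximal ideal at the image of $x$ generates a parameter ideal of $\OO_{Z,x}$ of colength at most $dm^2$. This proves the first assertion.

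A point of degree two lies on a $k$-line $\Lambda=V(l_1,\ldots,l_{N-1})$, where the $l_i$ are linear forms. Suppose that $\Lambda\subset X$, and write $f=\sum_ic_il_i$. Since $X$ is regular at $x$, some $c_i$ does not vanish at $x$. The Jacobian criterion then shows that $X$ is smooth at $x$. Under the second hypothesis, $\Lambda\cap X$ is therefore finite. Hence $n-2$ general linear combinations of the $l_i$ form a system of parameters of $\OO_{Z,x}$. Their colength is at most $dm^2/2$ by \eqref{eq:bezout}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:canonical}]
By Lemma \ref{lem:field}, we may assume that $k$ is finitely generated over $\F$. Put $v\coloneqq\ord_E$ and $a\coloneqq a_X(E)\geq0$, and suppose that
\begin{equation}\label{eq:maximal}
v(g_1)>ma,\qquad v(g_2)>ma.
\end{equation}
Let $x$ be the generic point of the center of $E$. Then $g_1,g_2$ form a regular sequence in the maximal ideal of $R\coloneqq\OO_{X,x}$. Let the $r_i$ be the weights given by Proposition \ref{prop:weights}.

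Suppose that $x$ is not closed. By Proposition \ref{prop:mult}, $g_1$ has order at most $m$ in $R$. By \eqref{eq:conormal}, some Hasse derivative of $g_1$ of order at most $m$ is then a unit. Proposition \ref{prop:weights}(1) and (2) give $v(g_1)\leq mr_1\leq ma$, contrary to \eqref{eq:maximal}. Thus $x$ is closed and $\dim R=n\geq3$.

Put $\delta\coloneqq[\kappa(x):k]$ and $w_i\coloneqq r_i/a$. Then
\[
w_1+\cdots+w_{n-1}\leq1,\qquad 0<w_n\leq w_i\quad\text{for all }i.
\]
Let $c\coloneqq2$ if $\delta=2$ and $X$ is not smooth at $x$, and let $c\coloneqq1$ otherwise. Put $\rho\coloneqq w_2/(1-w_1)\in(0,1]$. Proposition \ref{prop:weights}(3), Lemma \ref{lem:degree}, and \eqref{eq:maximal} give
\begin{equation}\label{eq:rho}
c<Nw_1w_2=Nw_1(1-w_1)\rho\leq\frac{N\rho}{4}.
\end{equation}
In particular, $N>4c$. This settles the case $N=4$, so we assume that $N\geq5$.

For $l\geq N-4$, the function $y(1-y)^l$ is strictly decreasing on $[1/(l+1),1]$, and $1/(l+1)\leq4/N$. Since $\rho>4c/N$, we obtain
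\begin{equation}\label{eq:calculus}
\frac{N\rho}{4}(1-\rho)^l<c\left(\frac{N-4c}{N}\right)^l\qquad(l\geq N-4).
\end{equation}
The average of the $N-4$ numbers $w_3,\ldots,w_{n-1}$ is at most
\[
\omega\coloneqq\frac{1-w_1-w_2}{N-4}=\frac{(1-w_1)(1-\rho)}{N-4}.
\]
Consequently,
\begin{equation}\label{eq:amgm}
w_3\cdots w_{n-1}\leq\omega^{N-4},\qquad w_n\leq\omega.
\end{equation}

Apply Proposition \ref{prop:forms} to $g_1$ with $\theta\coloneqq a(1-w_1)/N_x$. Since $k$ is infinite, there are forms $g_3,\ldots,g_n$ of a common degree $j$ such that $v(g_i)\geq\theta j$ for $i\geq3$ and $g_1,\ldots,g_n$ is a system of parameters of $R$.

\emph{Case 1: $X$ is smooth over $k$ at $x$.}
The ideal sheaf of a subscheme of length $\delta$ in $\PP^N_k$ is generated by forms of degree $\delta$. Hence there is a form $h$ of degree $\delta$ vanishing at $x$ such that $g_1,\ldots,g_{n-1},h$ is a system of parameters. We have $v(h)\geq r_n$. By \eqref{eq:bezout}, the colength of this system is at most $Nm^2j^{n-3}$. Proposition \ref{prop:weights}(4) gives $a^2\theta^{n-3}\leq Nr_1\cdots r_{n-1}$, that is,
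\[
\left(\frac{1-w_1}{N}\right)^{N-4}\leq Nw_1\cdots w_{n-1}.
\]
By \eqref{eq:rho} and \eqref{eq:amgm}, this implies
\[
\left(\frac{N-4}{N}\right)^{N-4}\leq\frac{N\rho}{4}(1-\rho)^{N-4},
\]
which contradicts \eqref{eq:calculus}.

\emph{Case 2: $X$ is not smooth over $k$ at $x$.}
A regular $k$-rational point is smooth, so $\delta\geq2$. Applying \eqref{eq:bezout} and Proposition \ref{prop:weights}(4) to $g_1,\ldots,g_n$ gives $\delta a^2\theta^{n-2}\leq Nr_1\cdots r_n$, that is,
\[
\delta\left(\frac{1-w_1}{N+1}\right)^{N-3}\leq Nw_1\cdots w_n.
\]
By \eqref{eq:rho}, \eqref{eq:amgm}, and \eqref{eq:calculus}, we obtain
\begin{equation}\label{eq:last}
\delta\left(\frac{N-4}{N+1}\right)^{N-3}
\leq\frac{N\rho}{4}(1-\rho)^{N-3}
<c\left(\frac{N-4c}{N}\right)^{N-3}.
\end{equation}
If $\delta\geq3$, then $c=1$, and \eqref{eq:last} gives $\delta<(1+1/N)^{N-3}<3$. If $\delta=2$, then $c=2$ and $N>8$, and \eqref{eq:last} gives $N(N-4)<(N+1)(N-8)$. Both are impossible.
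\end{proof}

\subsection{Birational maps and examples}\label{subsec:rigidity}

The field $k$ is again arbitrary. We give the Noether--Fano argument in full, working on the normalized graph in place of a resolution.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X\dashrightarrow Y$ be a birational map to a normal projective variety. Let $W$ be the normalization of its graph, with projections $\pi\colon W\to X$ and $\nu\colon W\to Y$. For a $\Q$-divisor $G$ on $W$, define $e(G)\in\Q$ by $\pi_*G\sim_\Q e(G)H$. For a $\Q$-Cartier divisor $G$ on $Y$, put $e(G)\coloneqq e(\nu^*G)$. If a multiple of such a divisor has two $k$-linearly independent sections, then $e(G)>0$, since $H^0(X,\OO_X)=k$.

Let $L$ be an ample Cartier divisor on $Y$, and put $m\coloneqq e(L)>0$. Write $\nu^*L\sim m\pi^*H-B$ with $B$ supported on the $\pi$-exceptional divisors. By homogeneous prime avoidance, some $|jL|$ has two members whose pullbacks to $W$ have no common component. Their pushforwards to $X$ are defined by forms $g_1,g_2$ of degree $jm$, and the pullback of each $V(g_i)$ to $W$ is at least $jB$. Theorem \ref{thm:canonical} gives $B\leq m(K_W-\pi^*K_X)$. As $K_X\sim-H$, the divisor $K_W+\frac1m\nu^*L$ is $\Q$-linearly equivalent to an effective divisor. Pushing forward, we conclude that
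\begin{equation}\label{eq:NF}
K_Y+\frac{1}{e(L)}L\quad\text{is $\Q$-linearly equivalent to an effective divisor.}
\end{equation}

For (2), let $\phi\colon Y\to S$ be the given morphism and let $A$ be ample on $S$. Since $\dim S>0$, we have $e(\phi^*A)>0$. Apply \eqref{eq:NF} to $L+j\phi^*A$, restrict to the generic fiber, and let $j$ tend to infinity. This shows that the canonical class of the generic fiber is pseudoeffective. In particular, $Y$ cannot be of the form $\PP^1\times S$.

For (1), let $\phi\colon Y\to S$ be a Mori fiber space. Choose an ample Cartier divisor $L=-m'K_Y+\phi^*A$, where $m'>0$ and $A$ is ample on $S$. Restricting \eqref{eq:NF} to the generic fiber gives $e(L)\leq m'$. Since $Y$ is terminal, $G\coloneqq K_W-\nu^*K_Y$ is effective and contains every $\nu$-exceptional divisor. From $e(K_W)=-1$, we obtain
\[
e(L)=m'\bigl(1+e(G)\bigr)+e(\phi^*A).
\]
Both $e(G)$ and $e(\phi^*A)$ are nonnegative, so both vanish. Hence $\dim S=0$, $\rho(Y)=1$, and every $\nu$-exceptional divisor is $\pi$-exceptional.

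Suppose that a $\pi$-exceptional prime divisor maps onto a divisor $D\subset Y$. Then $D$ is $\Q$-Cartier and ample, so $e(D)>0$. But $\nu^*D$ is $\pi$-exceptional, so $e(D)=0$, a contradiction. Thus $X\dashrightarrow Y$ is an isomorphism in codimension one. It identifies the anticanonical rings, and taking $\Proj$ shows that it is an isomorphism.

Finally, $X\to\Spec k$ is itself a Mori fiber space, and every automorphism of $X$ preserves $H\sim-K_X$. Hence every birational self-map is linear.
\end{proof}

\begin{example}\label{ex}
Let $N\geq4$ be a power of $p$, let $k=\F_p(t_0,\ldots,t_N)$, and for $\epsilon\in\{0,1\}$ put
\[
X_\epsilon\coloneqq V\bigl(t_0x_0^N+\cdots+t_Nx_N^N+\epsilon x_0^{N-1}x_1\bigr)\subset\PP^N_k.
\]
The derivatives of the equation with respect to the $t_i$ have no common zero. Thus $X_\epsilon$ is the generic fiber of a smooth hypersurface in $\A^{N+1}\times\PP^N$ over $\A^{N+1}$, so it is regular. By Theorem \ref{thm:main}, it is birationally superrigid and not ruled over $k$.

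Over $k^{1/N}$, put $y\coloneqq\sum_it_i^{1/N}x_i$. The equation becomes $y^N+\epsilon x_0^{N-1}x_1=0$. Hence $X_0$ becomes a hyperplane of multiplicity $N$. The hypersurface $X_1$ is geometrically integral and becomes a cone over a rational plane curve. Its chart $x_0\neq0$ is then an affine space, so $X_1$ is rational over $k^{1/N}$.
\end{example}

\end{document}
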